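\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}


\begin{document}

\title{\bf Uniqueness of CR embeddings into spheres in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
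\maketitle

\section{Introduction}

The sphere $\Sp^{2N-1}=\partial\BB^N\subset\CC^N$ is to strongly pseudoconvex CR geometry what projective space is to K\"ahler geometry. In both subjects one asks whether a given manifold embeds into the model, how large the model has to be, and how many embeddings there are. In K\"ahler geometry the last two questions are settled by a theorem of Calabi [Ca]: an isometric embedding is unique up to congruence, whatever its codimension. No such statement can hold literally in CR geometry, because an embedding into a sphere may be followed by any of the many proper rational maps between balls. This paper proves the statement that takes its place.

Throughout, smooth means $C^\infty$, and CR maps are smooth. Restrictions of holomorphic maps are the main example. A real hypersurface is called real algebraic if it has a polynomial defining function.

Forstneri\v c [For1] and Faran [Fa2] showed that most real analytic strongly pseudoconvex hypersurfaces embed into no sphere, and Zaitsev [Za2] found explicit examples. For compact real algebraic hypersurfaces, after the work of Huang and Zaitsev [HZ], Huang, Li and Xiao [HLX] proved that there is no Whitney type theorem: no single sphere receives all the members of a certain family in $\CC^2$. Huang and Xiao [HX] then showed that some members of that family embed into no sphere at all. Kossovskiy and Xiao [KX] proved that a generic algebraic hypersurface of high degree does not embed transversally into a hyperquadric of given dimension.

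Uniqueness has been understood in two situations. The first is that of low codimension. Extending a theorem of Webster [We2], Ebenfelt, Huang and Zaitsev [EHZ] proved that an embedding of $M\subset\CC^n$ into $\Sp^{2N-1}$ is unique up to automorphisms of the sphere if $2(N-n)<n-1$; see Ebenfelt and Minor [EM] for the borderline case. These arguments rest on the Gauss equation, and [EHZ] allows no positive codimension when $M\subset\CC^2$. The second situation is that of an algebraic source. There every CR map into a sphere is algebraic by a theorem of Huang [Hu], and it is rational when $M$ is a sphere by a theorem of Forstneri\v c [For2]. This leaves the general case.

\medskip
{\bf Question}: {\it How are the CR maps of an arbitrary strongly pseudoconvex hypersurface into spheres of arbitrary dimensions related to each other?}
\medskip

The CR functions on a connected strongly pseudoconvex hypersurface $M$ form an integral domain. Hence the components of a CR map $f:M\to\CC^m$ generate a field $\CC(f)$. It is the function field of the smallest complex algebraic variety containing $f(M)$, which we denote by $V_f$. Our answer consists of the next two theorems, in which $M$ is not assumed to be algebraic, real analytic or compact.

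\begin{theorem}\label{th1}
For all $n,N,N'\ge2$ there is an integer $\kappa=\kappa(n,N,N')$ with the following property. Let $M\subset\CC^n$ be a connected smooth strongly pseudoconvex hypersurface, and let $F:M\to\Sp^{2N-1}$ and $G:M\to\Sp^{2N'-1}$ be non-constant CR maps.

{\rm(i)} Each component $G_j$ is algebraic over $\CC(F)$. More precisely, $P_j(F,G_j)\equiv0$ for a polynomial $P_j(\xi,t)$ of degree at most $\kappa$ whose leading coefficient in $t$ does not vanish identically on $F(M)$.

{\rm(ii)} If $F(M)$ lies in no complex algebraic hypersurface of degree at most $\kappa$, then $G=H\circ F$ for a proper rational map $H:\BB^N\to\BB^{N'}$, holomorphic over $\ov{\BB^N}$.
\end{theorem}

\begin{theorem}\label{th2}
Let $M\subset\CC^n$, $n\ge2$, be a connected smooth strongly pseudoconvex hypersurface that admits a non-constant CR map into some sphere. Then there is a CR map $F_0$ from $M$ into a sphere such that every CR map from $M$ into a sphere, of any dimension, has its components in $\CC(F_0)$.
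\end{theorem}

By Theorem \ref{th1}(i), the number $\dim V_F$ does not depend on the non-constant map $F$. It is a CR invariant of $M$ and a lower bound for $N$. Under the hypothesis of (ii) we have $N'\ge N$, and if $N'\le2N-2$, then $G$ differs from $(F,0)$ by an automorphism of the target sphere, by Faran's linearity theorem [Fa1]. That hypothesis asks only that finitely many monomials in $F$ be linearly independent. Thus {\it in every codimension, an embedding is rigid unless its image satisfies an algebraic equation of bounded degree}. One consequence is an exact form of the failure of the Whitney type theorem.

\begin{corollary}\label{cor3}
Let $N\ge n\ge2$. For every sufficiently large integer $k$, the compact, strongly convex, real algebraic hypersurface
\begin{equation}\label{eqMk}
\Big\{z\in\CC^n:\ \|z\|^2+\sum_{j=1}^{N-n}|z_1|^{2k^j}=1\Big\}
\end{equation}
embeds holomorphically into $\Sp^{2N-1}$. On each connected open piece, this embedding is the only non-constant CR map into $\Sp^{2N-1}$ up to automorphisms of the sphere, and every CR map into a smaller sphere is constant.
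\end{corollary}

The same method produces obstructions to existence, for all algebraic targets at once. Forstneri\v c [For3] proved by a category argument that most real analytic hypersurfaces do not embed transversally into any real algebraic hypersurface. Huang, Ji and Yau [HJY] and Gaussier and Merker [GM] gave explicit hypersurfaces that are not equivalent to algebraic ones, among them the following, taken near the origin of $\CC^2$, with $y=\im z$:
\begin{gather}
\im w=e^{|z|^2}-1,\label{eqHJY}\\
\im w=\sin y^2,\quad \tan y^2,\quad \sinh y^2,\quad \tanh y^2\quad\text{or}\quad e^{e^y-1}-1.\label{eqGM}
\end{gather}
Zaitsev [Za2] records as open the question whether such examples embed transversally into algebraic hypersurfaces of higher dimension. We show that these do not.

\begin{theorem}\label{th4}
Let $M$ be a connected open piece of one of the hypersurfaces \eqref{eqHJY}, \eqref{eqGM}, or of the compact strongly convex hypersurface $\{e^{|z|^2}+|w|^2=2\}$. If a CR map $f$ sends $M$ into a real algebraic set $X\subset\CC^m$, then $V_f\subset X$. In particular, $M$ has no transversal holomorphic map into a real algebraic hypersurface of any dimension.
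\end{theorem}

All these results come from one transcendence inequality, which holds in any CR codimension. Finite type is meant in the sense of Kohn and Bloom--Graham, and $V_f$ and $\CC(f)$ are defined as before.

\begin{theorem}\label{th5}
Let $M\subset\CC^n$ be a connected smooth generic submanifold of codimension $c$, of finite type at each point, and let $f:M\to\CC^m$ be a CR map.

{\rm(i)} Every real algebraic set $X_0$ containing $f(M)$ satisfies
\begin{equation}\label{eqAS}
\dim_\RR X_0\ \ge\ 2\dim_\CC V_f-c.
\end{equation}

{\rm(ii)} Suppose that equality holds for some $X_0$. Let $G$ be a CR map from $M$ into a real algebraic set $X$ that contains no germ of a complex curve at any point of $G(M)$. Then $G$ is algebraic over $\CC(f)$. Near each point $q$ of a dense open subset of $M$, we have $G=H\circ f$, where $H$ is holomorphic near the smooth point $f(q)$ of $V_f$ and maps into $X$ a real submanifold of $V_f$ of codimension $c$, which passes through $f(q)$ and lies in $X_0$.
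\end{theorem}

For a hypersurface, \eqref{eqAS} says that there is at most one independent algebraic relation linking its CR functions with their conjugates. When $M$ is algebraic and $f$ is the identity, (ii) is the algebraicity theorem of Huang [Hu] and Zaitsev [Za1], in a line of work begun by Webster [We1] and continued in [BER1]. For algebraic $M$, the Zariski closure of the graph of a map was studied by Coupet, Meylan and Sukhov [CMS] and by Merker [Me]. We know of no earlier result of this kind for a non-algebraic source. In another direction, let $M=\Gamma+i\RR^n$, where $\Gamma\subset\RR^n$ is a connected real analytic submanifold lying in no affine hyperplane, and let $f=(z_1,\dots,z_n,e^{z_1},\dots,e^{z_n})$. Then \eqref{eqAS} says that the functions $x_j,e^{x_j}$ on $\Gamma$ have transcendence degree at least $n+\dim\Gamma$. This is a case of Ax's theorem [Ax] on Schanuel's conjecture.

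We borrow from [Ax] the use of K\"ahler differentials and their Lie derivatives, and combine it with the Segre chains of Baouendi, Ebenfelt and Rothschild [BER1], [BER2]. The passage to bounded degrees is a compactness argument, of the kind used for uniform versions of Ax's theorem (see Kirby [Ki]). It gives no explicit value of $\kappa$.

\section{Proof of Theorem \ref{th5}}

We work first with formal power series and return to smooth functions at the end of the section.

Let $\rr$ be an ordered field and let $\kk=\rr(i)$, with its conjugation. Until Lemma \ref{lemlimit}, only $\rr=\RR$ is needed. A formal generic submanifold of codimension $c$ is given by $\phi\in\rr[[x,y,s]]^c$ without terms of degree less than two, where $x,y$ have $n-c$ components each and $s$ has $c$ components. Put
$$\cO=\kk[[x,y,s]],\qquad z=x+iy,\qquad w=s+i\phi,\qquad Z=(z,w).$$
Both $(Z,\bar z)$ and $(\bar Z,z)$ are systems of formal coordinates of $\cO$. In particular $w=Q(z,\bar Z)$ and $\bar w=\bar Q(\bar z,Z)$ for a power series $Q$. Let $\bar L_j=\partial/\partial\bar z_j$ in the first system and $L_j=\partial/\partial z_j$ in the second. Write
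$$\cK,\qquad K,\qquad \bar K$$
for the fraction fields of $\cO$, $\kk[[Z]]$ and $\kk[[\bar Z]]$. Let $\cT$ be the $\cK$-span of the partial derivatives of $\cO$. It has dimension $2n-c$, and the $2(n-c)$ elements $L_j,\bar L_j$ are linearly independent in it.

\begin{lemma}\label{lemdescent}
{\rm(a)} The common kernel of the $\bar L_j$ in $\cK$ is $K$.

{\rm(b)} Let $W$ be a vector space over $K$. A $\cK$-subspace $\cN\subset\cK\otimes_KW$ that is stable under all $\bar L_j\otimes1$ is spanned by $\cN\cap W$.
\end{lemma}

\begin{proof}
(a) Let $a=a_1/a_2$ be in the kernel, with $a_1,a_2\in\cO$. Since $\bar L^\alpha a_1=a\bar L^\alpha a_2$ for all $\alpha$, we may assume that $a_2|_{\bar z=0}\ne0$. Then $a$ is an element of $K[[\bar z]]$ whose $\bar z$-derivatives vanish, so $a\in K$.

(b) Fix a basis of $W$ and argue by induction on the number of non-zero coordinates of $u\in\cN\setminus\{0\}$. We may assume that one coordinate is $1$. If all $\bar L_ju$ vanish, then $u\in W$ by (a). Otherwise some $u'=\bar L_ju\in\cN$ is non-zero, and its support is strictly contained in that of $u$. For a suitable $a\in\cK$, the support of $u-au'$ is also strictly smaller. The induction hypothesis applies to both vectors.
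\end{proof}

Next we introduce the Segre chains. Let $\cO_l$ be the ring of power series over $\kk$ in the variables $Z^0,\chi^1,z^1,\dots,\chi^l,z^l$, and let $\cK_l$ be its fraction field. Define recursively
$$\zeta^j=\big(\chi^j,\bar Q(\chi^j,Z^{j-1})\big),\qquad Z^j=\big(z^j,Q(z^j,\zeta^j)\big),\qquad 1\le j\le l.$$
The components of $(Z^{j-1},\chi^j)$ have independent linear parts, and so do those of $(\zeta^j,z^j)$. Hence the substitutions
\begin{equation}\label{eqlinks}
(Z,\bar Z)\mapsto(Z^{j-1},\zeta^j),\qquad (Z,\bar Z)\mapsto(Z^j,\zeta^j)
\end{equation}
define field embeddings $\cK\to\cK_l$. We call them the links of the chain. Let $K^j\subset\cK_l$ be the image of $K$ under $Z\mapsto Z^j$.

From now on we assume one of the following conditions.
\begin{itemize}
\item[(A)] $\rr=\RR$, and $\phi$ is the Taylor series of the graphing function of a smooth generic submanifold of finite type at $0$.
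\item[(B)] $c=1$, and the Levi matrix $(\phi_{z_j\bar z_k}(0))$ is not zero.
\end{itemize}

\begin{lemma}\label{lemchain}
For some $l$, the fields $K^0$ and $K^l$ are linearly disjoint over $\kk$. Under {\rm(B)} one can take $l=1$.
\end{lemma}

\begin{proof}
We claim that for some $l$ the Jacobian matrix of $Z^l$ with respect to $(\chi^1,z^1,\dots,\chi^l,z^l)$ has rank $n$ over $\cK_l$. Under (A), set $Z^0=0$. Then $Z^l$ is the $2l$-th iterated Segre mapping. The theorem of [BER2] states that a smooth generic submanifold is of finite type at $0$ if and only if its formal iterated Segre mappings have generic rank $n$ from some index on. Under (B), the last component of $Z^1$ contains the terms $2i\phi_{z_j\bar z_k}(0)z^1_j\chi^1_k$. It therefore depends on $\chi^1$, and the claim holds with $l=1$.

It follows that $(Z^0,Z^l)$ has rank $2n$. The substitution $h\mapsto h(Z^0,Z^l)$, defined on power series in $2n$ variables, is then injective. Indeed, by the chain rule its kernel is stable under differentiation, and it is a proper ideal. This gives the lemma.
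\end{proof}

For a field $E\supset\kk$, let $\Omega_E$ be the $E$-vector space of K\"ahler differentials over $\kk$. It is generated by symbols $da$, $a\in E$, subject only to $\kk$-linearity and the Leibniz rule. Thus, for example, $d(e^z)$ and $dz$ are linearly independent. We use three standard facts, valid in characteristic zero (see [La, Ch.~VIII, \S5] and [Ax]).
\begin{itemize}
\item For $S\subset E$, the span of $\{da:a\in S\}$ has dimension $\td_\kk\kk(S)$. It contains $db$ if and only if $b$ is algebraic over $\kk(S)$.
\item For $E\subset E'$, the natural map $E'\otimes_E\Omega_E\to\Omega_{E'}$ is injective.
\item A $\kk$-derivation $v$ of $E$ defines a contraction $\iota_v(a\,db)=a\,v(b)$ and a Lie derivative $\cL_v(a\,db)=v(a)\,db+a\,d(v(b))$ on $\Omega_E$.
\end{itemize}
For $S\subset\cK$, we write $[S]\subset\Omega_\cK$ for the $\cK$-span of $\{da:a\in S\}$, and we put
$$A=[K]=\cK\otimes_K\Omega_K,\qquad B=[\bar K]=\cK\otimes_{\bar K}\Omega_{\bar K}.$$

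\begin{proposition}\label{propmain}
We have $\dim_\cK(A\cap B)\le c$. Consequently, for finite sets $S\subset K$ and $S'\subset\bar K$,
\begin{equation}\label{eqformal}
\td_\kk\kk(S,S')\ \ge\ \td_\kk\kk(S)+\td_\kk\kk(S')-c.
\end{equation}
\end{proposition}

\begin{proof}
Let $\pi:\Omega_\cK\to\cT^*$ be given by $\pi(\omega)(v)=\iota_v\omega$. Put $A_0=A\cap\ker\pi$ and $B_0=B\cap\ker\pi$. For $f\in K$, write $f_j=\partial f/\partial Z_j$ and
$$\delta f=df-\sum_jf_j\,dZ_j.$$
The chain rule gives $\delta f\in A_0$. The space $A$ is spanned by the $\delta f$ and the $dZ_j$, and the $\pi(dZ_j)$ are linearly independent because $Z$ is part of a coordinate system. Hence $A_0$ is spanned by the $\delta f$.

Let $v\in\cT$ and put $v_j=v(Z_j)$. Then
\begin{equation}\label{eqLie}
\cL_v\delta f=d\Big(\sum_jf_jv_j\Big)-\sum_{j,k}f_{jk}v_k\,dZ_j-\sum_jf_j\,dv_j=\sum_kv_k\,\delta f_k.
\end{equation}
The terms $dv_j$, which need not lie in $A$, have cancelled. Thus $A_0$ is stable under $\cL_v$ for {\it every} $v\in\cT$. The same holds for $B_0$, and hence for $\cN=A_0\cap B_0$.

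Since $\bar L_j$ kills $K$, the operator $\cL_{\bar L_j}$ acts on $A=\cK\otimes_K\Omega_K$ as $\bar L_j\otimes1$. By Lemma \ref{lemdescent}, $\cN$ is spanned by $\cN_1=\cN\cap\Omega_K$. In the same way, using the $L_j$, it is spanned by $\cN_2=\cN\cap\Omega_{\bar K}$.

Take $l$ as in Lemma \ref{lemchain}. In $\Omega_{\cK_l}$, let $\cN_1^j$ be the $\cK_l$-span of the image of $\cN_1$ under $Z\mapsto Z^j$, and let $\cN_2^j$ be the span of the image of $\cN_2$ under $\bar Z\mapsto\zeta^j$. As $\cN_1$ and $\cN_2$ have the same span over $\cK$, the links \eqref{eqlinks} give
$$\cN_1^0=\cN_2^1=\cN_1^1=\dots=\cN_2^l=\cN_1^l.$$
By Lemma \ref{lemchain}, the differentials of $K^0$ and those of $K^l$ span subspaces with zero intersection. Hence $\cN_1^0=0$. It follows that $\cN_1=0$ and $\cN=0$.

So $\pi$ is injective on $A\cap B$. Its image annihilates all the $\bar L_j$ and all the $L_j$, and therefore has dimension at most $(2n-c)-2(n-c)=c$. Finally, \eqref{eqformal} follows from $[S]\cap[S']\subset A\cap B$.
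\end{proof}

The next lemma carries formal identities back to smooth functions.

\begin{lemma}\label{lemregular}
Let $u=(u_1,\dots,u_m)$ be smooth complex-valued functions on a manifold $M$. There is a residual set of points $p\in M$ with the following property. If $P$ is a polynomial of degree at most $k$, and all derivatives of $P(u)$ of order at most $\binom{m+k}{k}$ vanish at $p$, then $P(u)$ vanishes near $p$.
\end{lemma}

We call such points {\it regular} for $u$.

\begin{proof}
It suffices to find a dense open set that works for a given $k$. Let $e=\binom{m+k}{k}$, and let $U:M\to\CC^e$ list the monomials in $u$ of degree at most $k$. Let $W_j(x)$ be the span of the derivatives of $U$ of order at most $j$ at $x$. The functions $\dim W_j$, $0\le j\le e$, are lower semicontinuous with values in $\{1,\dots,e\}$. They are thus locally constant on a dense open set. Near a point $p$ of this set, $W_j=W_{j+1}$ for some $j<e$. Then $W_j$ is a subbundle of the trivial bundle that is preserved by differentiation, so it is constant near $p$. Now $P(u)=\lambda\circ U$ for a linear form $\lambda$ that kills $W_j(p)$, and $U(x)\in W_j(p)$ for $x$ near $p$.
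\end{proof}

We shall also use unique continuation. The support of a CR function on a generic submanifold is a union of CR orbits [Tr, Ch.~II]. Hence, if $M$ is connected and everywhere of finite type, a CR function that vanishes on a non-empty open set vanishes identically. This is why $\CC[f]$ is a domain and $V_f$ is irreducible. The Taylor series of a CR function is killed by the $\bar L_j$, so it lies in $\CC[[Z]]$. At a point that is regular for $(f,\bar f)$, taking Taylor series therefore {\it embeds $\CC(f)$ into $K$}.

\begin{proof}[\bf Proof of Theorem \ref{th5}]
(i) Choose $p$ regular for $(f,\bar f)$. By \eqref{eqformal}, the Taylor series of $\re f$ and $\im f$ at $p$ generate a field of transcendence degree at least $2\dim V_f-c$. They satisfy all the equations of $X_0$, and \eqref{eqAS} follows.

(ii) Put $g=(f,G)$, and let $\mathrm{pr}:V_g\to V_f$ be the projection, which is dominant. Let $p$ be regular for $(g,\bar g)$. The real polynomials $R$ such that $R\circ g$ vanishes near $p$ are those for which $R\circ g$ has zero Taylor series, so they form a prime ideal. It is the ideal of an irreducible real algebraic set $Y\subset V_g\cap(\CC^m\times X)$, which contains the image of a neighborhood of $p$. Define $Y'\subset V_f\cap X_0$ in the same way from $f$. Then $\mathrm{pr}(Y)\subset Y'$. By (i), applied to a neighborhood of $p$, and by the hypothesis,
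$$\dim Y\ge2\dim V_g-c,\qquad\dim Y'=2\dim V_f-c.$$

Consider the following conditions on a point $q$ near $p$: that $g(q)$ be a non-singular point of $V_g$ and of $Y$, that $f(q)$ be a non-singular point of $V_f$ and of $Y'$, and that $\mathrm{pr}$ be a submersion at $g(q)$. Each holds outside the zero set of a polynomial in $(g,\bar g)$ with non-zero Taylor series at $p$. So they all hold at points $q$ arbitrarily close to $p$.

Near such a $g(q)$, the set $Y$ is a submanifold of $V_g$ of codimension at most $c$, contained in the submanifold $\mathrm{pr}^{-1}(Y')$ of codimension $c$. The two therefore coincide near $g(q)$. In particular, the germ at $g(q)$ of the fiber of $\mathrm{pr}$ lies in $Y$, and hence in $\{f(q)\}\times X$. This germ is a complex manifold, so it is a point. We conclude that $\dim V_g=\dim V_f$, which means that $G$ is algebraic over $\CC(f)$. The second component $H$ of the local inverse of $\mathrm{pr}$ satisfies $G=H\circ f$ near $q$ and maps the germ of $Y'$ into $X$. Since regular points are dense, the proof is complete.
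\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

We return to the formal setting and assume (B). For vectors $u,v$ over $\cK$, write $u\cdot v=\sum u_jv_j$. A sum of squares in $\rr[[x,y,s]]$ vanishes only if each term does, so
\begin{equation}\label{eqaniso}
u\cdot\bar u=0\quad\Longrightarrow\quad u=0.
\end{equation}
By a {\it formal sphere map} we mean a vector $F$ with entries in $\kk[[Z]]$ such that $F\cdot\bar F=1$ in $\cO$. We fix a non-constant formal sphere map $F$, and we let $G$ be any formal sphere map, with $N'$ components.

\begin{lemma}\label{lemomega}
The space $A\cap B$ is spanned by $\omega=\sum_j\bar F_j\,dF_j$, and $\omega\in[F]\cap[\bar F]$.
\end{lemma}

\begin{proof}
Differentiating $F\cdot\bar F=1$ gives $\omega=-\sum F_j\,d\bar F_j$, which proves the second statement. By Proposition \ref{propmain}, it remains to see that $\omega\ne0$. We have $\iota_{L_k}\cL_{\bar L_k}\omega=L_kF\cdot\ov{L_kF}$. If $\omega=0$, then $L_kF=0$ for all $k$ by \eqref{eqaniso}. Under (B), the $L_k,\bar L_k$ and their brackets span $\cT$, so $F$ would be constant.
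\end{proof}

The following lemma is a form of the reflection argument of [For2] and [Hu]. Lemma \ref{lemomega} takes over the role played there by the algebraicity of the source.

\begin{lemma}\label{lemreflect}
Let $E_0$ be the field of all elements of $E_1=\kk(F,\bar F,\bar G)$ that are algebraic over $\kk(F)$. Then $E_0\subset K$, and the components of $G$ lie in the compositum $E_0\bar E_0$.
\end{lemma}

\begin{proof}
The $\bar L_j$ kill $\kk(F)$ and hence its algebraic extension $E_0$. So $E_0\subset K$. Put $B'=[\bar F,\bar G]$. We have
$$\td_{E_0}E_1=\dim B'-\dim([F]\cap B'),\qquad \td_K(KE_1)=\dim B'-\dim(A\cap B').$$
By Lemma \ref{lemomega}, both intersections equal $\cK\omega$. Thus $E_1$ is free from $K$ over $E_0$. Since $E_0$ is algebraically closed in $E_1$ and the characteristic is zero, $E_1$ is a regular extension of $E_0$. A regular extension that is free from $K$ is linearly disjoint from $K$ [La, Ch.~VIII, Theorem 4.12]. It follows that the $K$-vector space
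$$\mathcal R=\{(b,\beta)\in K^{N'}\times K:\ b\cdot\bar G=\beta\}$$
has a basis $(b^\mu,\beta^\mu)$ with all entries in $E_0$.

As $\beta$ is determined by $b$, the vectors $b^\mu$ are linearly independent over $K$, and hence over $\cK$. By \eqref{eqaniso}, their Gram matrix $(b^\mu\cdot\bar b^\lambda)$ is invertible. Now $(G,1)\in\mathcal R$, so $G=\sum x_\mu b^\mu$ with $x_\mu\in K$. Conjugating $b^\lambda\cdot\bar G=\beta^\lambda$, we obtain
$$\sum_\mu(b^\mu\cdot\bar b^\lambda)\,x_\mu=\bar\beta^\lambda\qquad\text{for all }\lambda.$$
By Cramer's rule, $x_\mu\in E_0\bar E_0$.
\end{proof}

\begin{proposition}\label{propdegree}
The field $\kk(F,G)$ is a finite extension of $\kk(F)$. Its degree is bounded by a number that depends on $\phi$ and $F$, but not on $G$ or $N'$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemreflect}, $G_j$ is algebraic over $\kk(F,\bar F)$. Using Lemma \ref{lemomega}, we get
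$$dG_j\in A\cap([F]+[\bar F])=[F]+(A\cap[\bar F])=[F].$$
So $G$ is algebraic over $\kk(F)$.

Put $E=E_0(G)\subset K$. Since $\bar E$ contains $\bar F$ and $\bar G$, we have $E_0\subset E_1\subset\bar E(F)$. Together with Lemma \ref{lemreflect}, this gives the first of the inclusions
\begin{equation}\label{eqincl}
E\subset\bar E(F),\qquad\bar E\subset K(\bar F),
\end{equation}
and the second follows by conjugation. Consider the chain with $l=1$. Apply the link $(Z,\bar Z)\mapsto(Z^1,\zeta^1)$ to the first inclusion in \eqref{eqincl}, and the link $(Z,\bar Z)\mapsto(Z^0,\zeta^1)$ to the second. These links agree on $\bar K\supset\bar E$. Hence the components of $G(Z^1)$ belong to
$$\Lambda=K^0\big(F(Z^1),\bar F(\zeta^1)\big).$$
This field does not depend on $G$, and it is finitely generated over $\Lambda_0=K^0(F(Z^1))$. The algebraic closure of $\Lambda_0$ in $\Lambda$ therefore has some finite degree $D$ over $\Lambda_0$, and it contains $G(Z^1)$. Since $K^0$ and $K^1$ are linearly disjoint over $\kk$,
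$$[\kk(F,G):\kk(F)]=[\Lambda_0(G(Z^1)):\Lambda_0]\le D.$$
This proves the proposition.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th2}]
Fix a non-constant CR map $F$ from $M$ into a sphere. Let $G^1,G^2,\dots$ be any sequence of CR maps from $M$ into spheres. By Baire's theorem, some point is regular for all the maps $(F,G^\nu)$. Proposition \ref{propdegree}, applied to the Taylor series at that point, shows that the degrees $[\CC(F,G^\nu):\CC(F)]$ are finite and bounded. As the sequence was arbitrary, there is a map $G$ into a sphere for which $[\CC(F,G):\CC(F)]$ is largest.

Put $F_0=(F,G)/\sqrt2$. If $G'$ is a CR map into a sphere, then so is $(G,G')/\sqrt2$. By maximality, $\CC(F,G,G')=\CC(F,G)=\CC(F_0)$.
\end{proof}

To obtain the bounds in Theorem \ref{th1}, we pass to a limit. Fix a non-principal ultrafilter on the positive integers, and use ``almost all'' in its sense. Let $\rr$ be the corresponding ultrapower of $\RR$, that is, the ring of real sequences modulo equality for almost all indices. It is an ordered field, and $\kk=\rr(i)$ is the ultrapower of $\CC$. A sequence of complex power series defines, coefficient by coefficient, a power series over $\kk$, which we call its limit. Every polynomial over $\kk$ is the limit of a sequence of polynomials of bounded degree.

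\begin{lemma}\label{lemlimit}
Let $M_\nu\subset\CC^n$ be smooth strongly pseudoconvex hypersurfaces, let $f_\nu:M_\nu\to\CC^m$ be CR maps, and let $p_\nu$ be regular for $(f_\nu,\bar f_\nu)$. Write $M_\nu$ as a graph over its tangent space, in affine coordinates centered at $p_\nu$. Let $\phi$ and $f$ be the limits of the Taylor series of the graphing functions and of the $f_\nu$. Then $\phi$ satisfies {\rm(B)} and $f\in\kk[[Z]]^m$. If $P$ is the limit of polynomials $P_\nu$ of bounded degree, then
$$P(f,\bar f)=0\quad\Longleftrightarrow\quad P_\nu(f_\nu,\bar f_\nu)=0\text{ near }p_\nu\text{ for almost all }\nu.$$
\end{lemma}

\begin{proof}
Limits commute with conjugation. They also commute with sums, products and substitution of series without constant term, since each coefficient of the result is a polynomial in finitely many coefficients of the data. Thus $f\in\kk[[Z]]^m$, and the implication from right to left holds. One of the finitely many entries of the Levi matrix is non-zero for almost all $\nu$, which gives (B). Finally, let $k$ bound the degrees of the $P_\nu$. If $P(f,\bar f)=0$, then for almost all $\nu$ the finitely many derivatives of $P_\nu(f_\nu,\bar f_\nu)$ of order at most $\binom{2m+k}{k}$ vanish at $p_\nu$. Now use the regularity of $p_\nu$.
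\end{proof}

\begin{lemma}\label{lemdense}
For all $n,N,D$ there is an integer $\kappa'$ with the following property. Let $M\subset\CC^n$ be a connected smooth strongly pseudoconvex hypersurface, and let $F:M\to\Sp^{2N-1}$ be a CR map whose image lies in no complex algebraic hypersurface of degree at most $\kappa'$. If $R(\xi,\eta)$ is a polynomial of degree at most $D$, and $R(F,\bar F)$ vanishes on a non-empty open subset of $M$, then $R(\xi,\bar\xi)$ vanishes on $\Sp^{2N-1}$.
\end{lemma}

\begin{proof}
Suppose not. For each $\nu$, choose a counterexample $(M_\nu,F_\nu,R_\nu)$ with $\kappa'=\nu$, and a regular point $p_\nu$ in the open set where $R_\nu(F_\nu,\bar F_\nu)=0$. Let $F$ and $R$ be the limits. By Lemma \ref{lemlimit} and unique continuation, the components of $F$ are algebraically independent over $\kk$. Hence $\td_\kk\kk(F,\bar F)\ge2N-1$ by \eqref{eqformal}. The prime ideal of relations of $(F,\bar F)$ in $\kk[\xi,\eta]$ thus has height at most one. It contains the irreducible polynomial $\xi\cdot\eta-1$, and so it is generated by this polynomial. Therefore $R=(\xi\cdot\eta-1)S$ for some polynomial $S$. It follows that $\xi\cdot\eta-1$ divides $R_\nu$ for almost all $\nu$, which is a contradiction.
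\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th1}]
(i) Suppose that no bound works. Then there are triples $(M_\nu,F_\nu,G_\nu)$ such that the first component of $G_\nu$ has no equation of the required kind of degree at most $\nu$. Choose points $p_\nu$ that are regular for $(F_\nu,G_\nu,\bar F_\nu,\bar G_\nu)$ and at which the differential of $F_\nu$ is not zero. The limits $F$ and $G$ are formal sphere maps, and $F$ is non-constant. By Proposition \ref{propdegree}, $P(F,G_1)=0$ for a polynomial $P(\xi,t)$ over $\kk$ whose leading coefficient $a(\xi)$ satisfies $a(F)\ne0$. By Lemma \ref{lemlimit} and unique continuation, we obtain equations of the required kind, of bounded degree, for almost all $\nu$. This contradiction proves (i), with some bound $\kappa_1$.

(ii) Take the polynomials $P_j$ given by (i). Replacing $P_j$ by a suitable derivative in $t$, we may assume that $\partial_tP_j(F,G_j)\not\equiv0$. By unique continuation, there is a point $q\in M$ at which none of these functions vanishes. The implicit function theorem gives a holomorphic map $H$ near $F(q)$ in $\CC^N$ such that $P_j(\xi,H_j(\xi))=0$, and such that $G=H\circ F$ near $q$. We claim that, if $\kappa$ is large enough, the function $h=\|H\|^2-1$ vanishes on a connected neighborhood $\Sigma$ of $F(q)$ in $\Sp^{2N-1}$.

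Let $e_j\ge1$ be the degree of $P_j$ in $t$, let $a_j(\xi)$ be its leading coefficient, and put $e=\prod_je_j^2$. Form
$$\prod_j\big(a_j(\xi)\bar a_j(\eta)\big)^e\ \prod\Big(T+1-\sum_jt_js_j\Big)=\sum_{l=0}^eR_l(\xi,\eta)\,T^l.$$
Here the second product runs over all choices, for each $j$, of a root $t_j$ of $P_j(\xi,\cdot)$ and a root $s_j$ of $\bar P_j(\eta,\cdot)$, counted with multiplicity. By the theorem on symmetric functions, the $R_l$ are polynomials of degree at most $D=2N'\kappa_1^{2N'+1}$. Near $F(q)$ we have
$$\sum_lR_l(\xi,\bar\xi)\,h(\xi)^l=0.$$
The coefficient $R_e(\xi,\bar\xi)=\prod_j|a_j(\xi)|^{2e}$ does not vanish identically on the sphere. Let $l_0$ be the least index for which $R_{l_0}(\xi,\bar\xi)$ has this property. If the real analytic function $h$ is not identically zero on $\Sigma$, we can cancel $h^{l_0}$ there. Then $R_{l_0}$ vanishes at the zeros of $h$ in $\Sigma$. Since $h\circ F=\|G\|^2-1=0$, we get $R_{l_0}(F,\bar F)=0$ near $q$. For $\kappa=\max\{\kappa_1,\kappa'(n,N,D)\}$, this contradicts Lemma \ref{lemdense}. The claim follows.

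Thus $H$ is a non-constant holomorphic map sending an open piece of $\Sp^{2N-1}$, $N\ge2$, into $\Sp^{2N'-1}$. By the theorems of Forstneri\v c [For2] and Cima--Suffridge [CS], such a map extends to a proper rational map from $\BB^N$ into $\BB^{N'}$ that is holomorphic over $\ov{\BB^N}$. The CR maps $G$ and $H\circ F$ agree near $q$, and hence on $M$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor3}]
Take $k>\max\{1,\kappa(n,N,N)\}$. The map
$$F(z)=\big(z_1,\dots,z_n,\ z_1^k,\ z_1^{k^2},\dots,z_1^{k^{N-n}}\big)$$
embeds \eqref{eqMk} into $\Sp^{2N-1}$. By the uniqueness of expansions in base $k$, distinct monomials in $F$ of degree less than $k$ are distinct monomials in $z$. So the hypothesis of Theorem \ref{th1}(ii) holds on every connected open piece. Every non-constant CR map from such a piece into $\Sp^{2N-1}$ is then $H\circ F$, where $H$ is a proper self-map of $\BB^N$. By Alexander's theorem [Al], $H$ is an automorphism. The image of $H\circ F$ lies in no complex hyperplane, because that of $F$ does not. This excludes non-constant maps into smaller spheres.
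\end{proof}

\section{Proof of Theorem \ref{th4}}

Although Theorem \ref{th4} concerns hypersurfaces, its proof uses Proposition \ref{propmain} in codimension two. We prove a general criterion.

\begin{proposition}\label{propexp}
Let $\phi$ and $t$ be real-valued real analytic functions on a domain in $\CC^{n-1}$, no non-trivial real linear combination of which is pluriharmonic. Let $M=\{\im w=\phi(z,\bar z)\}\subset\CC^n$. Suppose that there are a holomorphic map $h$, defined near $M$, and a number $\lambda\in\CC\setminus\{0\}$ such that $t$ and $e^{\lambda t}$, as functions on $M$, are both algebraic over the field generated by $h|_M$ and $\bar h|_M$. If a CR map $f$ sends a connected open piece of $M$ into a real algebraic set $X$, then $V_f\subset X$.
\end{proposition}

\begin{proof}
Consider the generic submanifold
$$\widetilde M=\{(z,w,u):\ \im w=\phi(z,\bar z),\ \im u=t(z,\bar z)\}\subset\CC^{n+1}.$$
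Up to non-zero constants, the iterated brackets of its CR vector fields and their conjugates include the fields
$$(\partial_z^\alpha\partial_{\bar z}^\beta\phi)\,\frac{\partial}{\partial\re w}+(\partial_z^\alpha\partial_{\bar z}^\beta t)\,\frac{\partial}{\partial\re u},\qquad\alpha\ne0,\ \beta\ne0.$$
If these did not span a plane at some point, a non-trivial complex combination of $\phi$ and $t$ would have no mixed Taylor terms there. Its real and imaginary parts would then be pluriharmonic, contrary to the hypothesis. So $\widetilde M$, and likewise $M$, is of finite type everywhere.

Suppose that some real polynomial vanishes on $X$ but not on $V_f$. Its complexification does not vanish on the irreducible variety $V_f\times\ov{V_f}$. Pass to Taylor series at a point $p\in M$ that is regular for $(f,\bar f)$. Then $\td\CC(f,\bar f)<2\td\CC(f)$, that is, $[f]\cap[\bar f]\ne0$. For $g=(f,h)$ we also have $[g]\cap[\bar g]\ne0$. With $\tau=\td\CC(g)$, this reads
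\begin{equation}\label{eqonerel}
\td\CC(g,\bar g)\le2\tau-1.
\end{equation}

Now work at a point of $\widetilde M$ above $p$. Put $\mu=\lambda/(2i)$, and apply \eqref{eqformal} with $c=2$ to
$$S=\{g,u,e^{\mu u}\},\qquad S'=\{\bar g,\bar u,e^{\mu\bar u}\}.$$
Since $g$ does not depend on $u$, each of these sets has transcendence degree $\tau+2$. Hence $\td\CC(S,S')\ge2\tau+2$. On $\widetilde M$, however,
$$\bar u=u-2it,\qquad e^{\mu\bar u}=e^{\mu u}e^{-\lambda t}.$$
So $\CC(S,S')$ is algebraic over $\CC(g,\bar g,u,e^{\mu u})$, and \eqref{eqonerel} gives $\td\CC(S,S')\le2\tau+1$. This contradiction proves the proposition.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th4}]
We apply Proposition \ref{propexp}. For \eqref{eqHJY}, take $t=|z|^2$, $\lambda=1$ and $h=(z,w)$, noting that $e^t=1+\im w$. For the first four hypersurfaces in \eqref{eqGM}, take $t=y^2$ and $h=(z,w)$, with $\lambda=i$ in the trigonometric cases and $\lambda=1$ in the hyperbolic ones. For the fifth, take $t=e^y=|e^{-iz/2}|^2$, $\lambda=1$ and $h=(z,w,e^{-iz/2})$.

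For the compact hypersurface, we may shrink $M$ without changing $V_f$. We can then write $w=e^{iw'}$, and the equation becomes
$$\im w'=-\tfrac12\log\big(2-e^{|z|^2}\big),\qquad|z|^2<\log2.$$
Take $t=|z|^2$, $\lambda=1$ and $h=(z,e^{iw'})$.

A harmonic function of $|z|$ on a disc is constant, and a harmonic function of $y$ alone is affine. So in each case no non-trivial combination of $\phi$ and $t$ is harmonic, and $V_f\subset X$. If $f$ is holomorphic, it maps a full neighborhood of $M$ into $V_f$, and hence into $X$. It is therefore not transversal.
\end{proof}

\begin{remark}
Suppose that a strongly pseudoconvex hypersurface is defined by a polynomial in finitely many holomorphic functions $f$ and their conjugates. Then equality holds in \eqref{eqAS}, and Theorem \ref{th5}(ii) shows that, near generic points, its maps into spheres all come from maps of a real algebraic hypersurface of $V_f$.

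For example, let $\epsilon>0$ be small, and let $M$ be the compact, strongly convex component of
$$|z|^2+|w|^2-\epsilon|e^z|^2=1$$
near the unit sphere. The map $f=(z,w,\sqrt\epsilon\,e^z)$ has $V_f=\CC^3$ and embeds $M$ into a hyperquadric with one negative Levi eigenvalue. The complex lines in this hyperquadric span its complex tangent spaces. Hence a holomorphic map sending a piece of it into a strongly pseudoconvex hypersurface is constant. By Theorem \ref{th5}(ii), no connected open piece of $M$ has a non-constant CR map into a strongly pseudoconvex real algebraic hypersurface of any dimension.
\end{remark}

\end{document}
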